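# Sampling frustrated Ising models on random regular graphs up to the Kesten–Stigum threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the antiferromagnetic Ising model and the $\pm J$ spin glass on a random $d$-regular graph. For every $d\ge3$ and every inverse temperature below the Kesten–Stigum threshold, we prove that Glauber dynamics from a random start mixes in $o(n^2)$ updates. We also give a polynomial-time sampler with exponentially small error. The main tool converts positivity of the Bethe Hessian into a Bochner inequality for the dynamics.

## 1. Results

Let $G$ be a $d$-regular graph on $n$ vertices with signs $J_e=\pm1$. Let $A$ and $A_J$ be its unsigned and signed adjacency matrices. Put
$$\pi(\sigma)\propto\exp\Big(\beta\sum_{uv\in E}J_{uv}\sigma_u\sigma_v\Big),\qquad \theta=\tanh\beta,\qquad \rho=\theta\sqrt{d-1}.$$
In both of our models $G$ is uniformly random. The *antiferromagnet* has $J\equiv-1$, and the *spin glass* has independent uniform signs. The Kesten–Stigum threshold is $\rho=1$.

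Glauber dynamics resamples each spin at rate one, so time $t$ corresponds to about $tn$ updates. Its Dirichlet form is $\mathcal E(F)=\sum_u\mathbb E_\pi\operatorname{Var}(F\mid\sigma_{V\setminus u})$.

**The problem and previous results.** It is a longstanding conjecture that these models can be sampled efficiently, by local Markov chains, whenever $\rho<1$. See [BHLLR] for the antiferromagnet and [BBD] for the spin glass. For the antiferromagnet, $\rho=1$ is the replica symmetry breaking point [CLMS] and is conjectured to be the limit of efficient sampling [BHLLR].

- Beyond tree uniqueness, the sampling results we know of require $\beta\le c/\sqrt{d-1}$ with $c<0.3$ [BB, EKZ, KLR, AKV, C+, MS].
- Approximate *counting* for the antiferromagnet was recently achieved for all $\rho<1$ [BHLLR, CWZ]. As [BHLLR] point out, this does not give a sampler, because the model is not self-reducible.
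- For the dense Sherrington–Kirkpatrick model, Bochner arguments reach about half of the critical value [W, BLO]. The whole high-temperature phase is covered by [OAI, DHMR], for Gaussian mean-field disorder.

We settle the sampling problem for every degree.

**Theorem 1.** Fix $d\ge3$ and $\beta>0$ with $\rho<1$, and take either model. There are $c>0$ and $m\in\mathbb N$ such that the following hold for every sequence $\omega_n\to\infty$.

(a) With high probability, every $F$ satisfies $\operatorname{Var}_\pi F\le\omega_n\mathcal E(F)+e^{-cn}\|F\|_\infty^2$.

(b) Start from uniform spins and run Glauber dynamics for time $\omega_nn$ at each of the inverse temperatures $\beta/m,2\beta/m,\dots,\beta$. With high probability, the output law is within $e^{-cn}$ of $\pi$ in total variation.

(c) Let $\nu_{\sigma,t}$ be the law at time $t$ of Glauber dynamics for $\pi$ started at $\sigma$. If $\sigma$ is uniform and independent of $(G,J)$, then for every fixed $\eta>0$, $\|\nu_{\sigma,\eta n}-\pi\|_{TV}\to0$ in probability.

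We do not prove mixing from the *worst* start for all $\rho<1$. For worst-case starts we reach three quarters of the threshold at large degree.

**Theorem 2.** Let $d$ exceed an absolute constant and let $\theta\le3/(4\sqrt d)$. There are $g,\gamma>0$ such that the spectral gap is at least $\gamma$ whenever $G$ has girth at least $g$, $\|A-\frac dn\mathbf 1\mathbf 1^T\|\le2\sqrt d$ and $\lambda_{\max}(A_J)\le2\sqrt d$. In both random models, for every $\omega_n\to\infty$, the gap is at least $1/\omega_n$ with high probability.

**Method and credit.** Fontan and Altafini [FA] show that frustration delays the first bifurcation of a signed network with sigmoidal interactions. They write the equilibrium equation as a linear equation in the *secant* slopes of the sigmoid, and stability as a condition on the *tangent* slopes. Both are controlled by the spectrum of the signed matrix, and uniqueness follows by continuation in the parameter.

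Belief propagation is such a network. We make the secant–tangent comparison in Section 4 and the continuation in Section 5. The main new step is Section 3, which passes from stability of this network to the Markov chain.

We also use tree estimates in the style of [BKMP, MSW], the Bochner method [G+, W], the Bethe Hessian [WF], locally stationary distributions [L+], random-order entropy [AP], planting [AC], and annealing through weak Poincaré inequalities [HMRW].

## 2. Notation and tree estimates

In Sections 2 and 3 the graph has maximum degree at most $d$ and couplings $|\beta_e|\le\beta$. We write $t_e=\tanh\beta_e$ and assume $\rho<1$. Constants $C$ depend only on fixed model parameters and on their subscripts.

Inner products and $\|\cdot\|$ of functions refer to $L^2(\pi)$, and $|\cdot|$ is the Euclidean norm. Write $B_r(v)$ for a ball and $N_r(\Lambda)$ for the $r$-neighbourhood of a set.

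Let $E_\Lambda$ be conditional expectation given the spins *outside* $\Lambda$, and let $\operatorname{Cov}_\Lambda$ be the corresponding covariance. Put
$$Q_\Lambda=I-E_\Lambda,\qquad H_\Lambda=\sum_{u\in\Lambda}Q_u,\qquad H=H_V .$$
The generator is $-H$, and $\mathcal E(F)=\sum_u\|Q_uF\|^2$. The projections $E_\Lambda,E_{\Lambda'}$ commute if the sets are nested, or are disjoint and non-adjacent.

Let $\partial_uF=\frac12(F|_{\sigma_u=1}-F|_{\sigma_u=-1})$, so that $Q_uF=(\sigma_u-E_u\sigma_u)\partial_uF$. All conditional spin probabilities are bounded below. Hence $\|Q_uF\|\asymp\|\partial_uF\|$, and $\|Q_\Lambda F\|^2\le C_{|\Lambda|}\sum_{u\in\Lambda}\|Q_uF\|^2$.

**Lemma 3.** Let $\Lambda$ induce a tree containing $v$. Let $\Lambda_k$ be the ball of radius $k$ about $v$ in this tree, with $\Lambda_{-1}=\emptyset$. For every configuration outside $\Lambda$:

(a) $E_\Lambda(E_{\Lambda_{k-1}}\sigma_v-E_\Lambda\sigma_v)^2\le2\rho^{2k}$.

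(b) $E_\Lambda(Q_\Lambda F)^2\le C\sum_{w\in\Lambda}E_\Lambda(Q_wF)^2$. This also holds for forests.

(c) $\operatorname{Cov}_\Lambda(F,\sigma_v)^2\le C\sum_{w\in\Lambda}\rho^{\operatorname{dist}(v,w)}E_\Lambda(Q_wF)^2$.

(d) If $S$ is connected, $N_k(S)\subset B\subset\Lambda$, and $|\varphi|\le1$ depends only on $\sigma_S$, then $E_\Lambda(E_B\varphi-E_\Lambda\varphi)^2\le C_{|S|}\rho^{2k}$.

*Proof.* An Ising model on a tree with any fields is a tree-indexed Markov chain. Since $|\tanh(h+\beta)-\tanh(h-\beta)|\le2\theta$, two copies can be coupled so that a disagreement crosses each edge with probability at most $\theta$.

(a) Put $f=E_{\Lambda_{k-1}}\sigma_v$. Under $E_\Lambda$,
$$\operatorname{Var}f=\operatorname{Cov}(f,\sigma_v)\le\tfrac12\big|\mathbb E[f\mid\sigma_v=1]-\mathbb E[f\mid\sigma_v=-1]\big|.$$
There are at most $2(d-1)^k$ spins at depth $k$. Each disagrees with probability at most $\theta^k$ and changes $f$ by at most $2\theta^k$.

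(b) Root the tree, let $T_w$ be the subtree at $w$, and put $V_w=E_\Lambda(E_{T_w\setminus w}F-E_{T_w}F)^2$. Revealing parents before children gives $E_\Lambda(Q_\Lambda F)^2\le\sum_wV_w$. Also $V_w\le CE_\Lambda\operatorname{Cov}_{T_w}(F,\sigma_w)^2$.

Let $D$ consist of the first $k$ levels of $T_w$. Then
$$\operatorname{Cov}_{T_w}(F,\sigma_w)=E_{T_w}[\sigma_wQ_DF]+\operatorname{Cov}_{T_w}(F,E_D\sigma_w).$$
Within $T_w$, the function $E_D\sigma_w$ depends only on the spins at depth $k$. So Cauchy–Schwarz, (a), and the same revealing process give
$$V_w\le C_k\sum_{x\in D}E_\Lambda(Q_xF)^2+C\rho^{2k}\sum_{x\in T_w,\ \operatorname{dist}(x,w)\le k}V_x .$$
Sum over $w$, and fix $k$ with $C(k+1)\rho^{2k}\le\frac12$. Forests follow by tensorization.

(c) Write $\sigma_v-E_\Lambda\sigma_v=\sum_k(E_{\Lambda_{k-1}}-E_{\Lambda_k})\sigma_v$. By (a) and (b) on $\Lambda_k$, the $k$th term has covariance with $F$ of size at most $C\rho^k(\sum_{w\in\Lambda_k}E_\Lambda(Q_wF)^2)^{1/2}$. Apply Cauchy–Schwarz in $k$.

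(d) By Jensen's inequality we may take $B=N_k(S)$. Each boundary spin in $\Lambda$ changes $E_B\varphi$ by at most $2\theta^k$. Apply (b). ∎

## 3. A positive Bethe Hessian excludes slow modes

Given $\sigma$, define belief propagation messages on directed edges by $\tanh h^0_{u\to v}=\sigma_u$ and
$$h^{L+1}_{u\to v}=\sum_{x\sim u,\ x\ne v}\operatorname{artanh}\big(t_{xu}\tanh h^L_{x\to u}\big).\tag{1}$$
For $L\ge1$ they are bounded by $d\beta$.

For $e=uv$, let $c^L_e(\sigma)$ be the correlation coefficient of the law on $\{\pm1\}^2$ proportional to $\exp(\beta_ess'+h^L_{u\to v}s+h^L_{v\to u}s')$. At large girth this is the law of $(\sigma_u,\sigma_v)$ under $E_{N_{L-1}(e)}$. We have $|c^L_e|\le\theta$, because $(c_e^L)^2$ is a product of two regression slopes of size at most $\theta$.

The *Bethe Hessian* $M(c)$ is the symmetric matrix whose only nonzero entries are
$$M(c)_{uu}=1+\sum_{e\ni u}\frac{c_e^2}{1-c_e^2},\qquad M(c)_{uv}=-\frac{c_{uv}}{1-c_{uv}^2}\quad(u\sim v).$$

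If $\operatorname{dist}(u,w)\ge2$, then $\langle Q_uF,Q_wF\rangle=\|Q_wQ_uF\|^2\asymp\|\partial_w\partial_uF\|^2$. The other pairs contribute $O(\mathcal E(F))$ to $\|HF\|^2$. Therefore
$$\sum_{u,w}\|Q_wQ_uF\|^2+\sum_{u\ne w}\|\partial_w\partial_uF\|^2\le C\big(\mathcal E(F)+\|HF\|^2\big).\tag{2}$$

Fix $\delta>0$. Let $\mathcal U_L$ be the set of $\sigma$ such that $M(c^L(\sigma'))\succeq\delta I$ fails for some $\sigma'$ that agrees with $\sigma$ outside a ball of radius $2L$.

**Proposition 4.** Consider a sequence of graphs with girth tending to infinity, and functions $F=F_n$ with $\mathcal E(F)=1$. Define the probability measure $\nu_F=\sum_u(Q_uF)^2\,\pi$. If $\nu_F(\mathcal U_L)\to0$ for all sufficiently large $L$, then $\|HF\|\not\to0$.

*Proof.* Suppose $\|HF\|\to0$, and put $X_u=Q_uF$. All radii below are fixed as $n\to\infty$, so all neighbourhoods that occur are trees. Passing to a subsequence, the limits
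$$\mu_j=\lim_n\sum_{\operatorname{dist}(u,w)=j}\|Q_wX_u\|^2$$
exist. By (2), $\tau(r):=\sum_{j\ge r}\mu_j\to0$ as $r\to\infty$. By Lemma 3(b), for $r'>r$,
$$\sum_u\|Q_{B_{r'}(u)\setminus B_r(u)}X_u\|^2\le C\tau(r)+o(1).\tag{3}$$

Steps 1–3 use the Hessian to localize the statement $HF\approx0$. Steps 4–5 test the localized statement against a local version of $F$.

**Step 1: truncation.** Let $r\ge2$ and $L\ge3r$. Put $Y_u=E_{B_{2L}(u)\setminus B_r(u)}X_u$, so that $Q_uY_u=Y_u$. We claim that
$$\sum_{\operatorname{dist}(u,w)\le r}\langle Y_u,Y_w\rangle\le\kappa(r)+o(1),\tag{4}$$
where $\kappa(r)\to0$ and $\kappa$ does not depend on $L$.

Fix $1\le k<r$. We have $\sum_{\operatorname{dist}\le k}\langle X_u,X_w\rangle\le\|HF\|^2$, since the omitted terms are nonnegative. By (3), pairs at distance at most $k$ therefore contribute at most $C_k\sqrt{\tau(r)}+o(1)$ to (4).

For the remaining pairs, $\langle Y_u,Y_w\rangle=\langle Q_wY_u,Q_uY_w\rangle$. If $\operatorname{dist}(u,w)<r$, commutation gives $\|Q_wY_u\|\le\|Q_wX_u\|$. If the distance is $r$, let $T$ be the part of $B_{2L}(u)\setminus B_r(u)$ below $w$. Then
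$$\|Q_wY_u\|\le\|Q_wE_TX_u\|\le\|Q_wX_u\|+\|Q_TX_u\|.$$
For fixed $u$ these sets $T$ are disjoint. By Lemma 3(b), the remaining pairs contribute at most $C\tau(k)+o(1)$. Taking $\kappa(r)=\min_k\big(C_k\sqrt{\tau(r)}+C\tau(k)\big)$ proves (4).

**Step 2: a sum of squares.** Let $B$ induce a tree, and condition on the spins outside $B$. For connected $S\subset B$ with $|S|\ge2$, consider the functions of $\sigma_S$ that are orthogonal to all functions of $\sigma_{S'}$, for all connected $S'\subsetneq S$. Let $\Pi_S^B$ project onto them.

Suppose $S'$ is connected and does not contain $S$. By the Markov property, conditioning a function of $\sigma_{S'}$ on $\sigma_S$ gives a function of $\sigma_{S\cap S'}$, or of a single spin if the sets are disjoint. So $\Pi^B_S$ kills it.

Thus the ranges of the $\Pi_S^B$ are orthogonal to each other, to constants and to single spins. By induction, the functions of $\sigma_\Lambda$, for connected $\Lambda$, are spanned by constants, the spins in $\Lambda$, and the ranges with $S\subset\Lambda$.

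Correlations multiply along paths. Hence the correlation matrix of the spins in $B$ has inverse $M(c^B)$, where $c^B$ lists the edge correlations. Let $a^B_v(Y)$ be the covariance of $Y$ with the standardized spin at $v$. For centred $Y,Y'$ we obtain
$$E_B[YY']=\sum_SE_B\big[\Pi^B_SY\cdot\Pi^B_SY'\big]+a^B(Y)^TM(c^B)\,a^B(Y').\tag{5}$$

Now suppose $B_{L-r}(u)\subset B\subset B_{2L}(u)$. Within $B$, the function $Y_u$ depends only on $\sigma_{B_r(u)}$, and $E_uY_u=0$. So $\Pi_S^BY_u=0$ unless $u\in S\subset B_r(u)$, and $a_v^B(Y_u)=0$ unless $v=u$.

Let $Z_{S,u}$ and $a_u$ denote $\Pi^B_SY_u$ and $a^B_u(Y_u)$ for the choice $B=B_{2L}(u)$, with $Z_{S,u}=0$ for $S$ outside this ball. For every $B$ as above and every edge $e\ni u$,
$$\|\Pi_S^BY_u-Z_{S,u}\|+\|a_u^B(Y_u)-a_u\|+\|a_u(c_e^B-c_e^L)\|\le C_r\rho^L\|X_u\|.\tag{6}$$

To see this, condition outside $B_{2L}(u)$. Then $a_u$ is constant, and $Y_u$ is a fixed function of $\sigma_{B_r(u)}$ with $\max Y_u^2\le C_rE_{B_{2L}(u)}Y_u^2$. The maps $\Pi^B_S$, $a_u^B$ and the number $c_e^B$ are Lipschitz functions of the $E_B$-law of $\sigma_{B_r(u)}$, whose atoms are at least $1/C_r$. By Lemma 3(d), this law is within $C_r\rho^L$ of the $E_{B_{2L}(u)}$-law in root mean square. The same holds for the set $N_{L-1}(e)$ that defines $c_e^L$. This proves (6).

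Apply (5) with $B=B_L(u)$ to each pair in (4), and then apply (6). This gives
$$\sum_S\Big\|\sum_uZ_{S,u}\Big\|^2+\mathbb E_\pi\big[a^TM(c^L)a\big]\le\kappa(r)+C_r\rho^L+o(1).$$
We have $\|M(c^L)\|\le C$ and $a_u^2\le E_{B_{2L}(u)}X_u^2$. So the event where $M(c^L)\succeq\delta I$ fails contributes at most $\nu_F(\mathcal U_L)$ to $\mathbb E_\pi|a|^2$. For large $L$ we conclude that
$$\sum_S\Big\|\sum_uZ_{S,u}\Big\|^2+\delta\sum_u\|a_u\|^2\le\kappa(r)+C_r\rho^L+o(1).\tag{7}$$

**Step 3: localization.** For connected $\Lambda$, put $P^L_\Lambda=E_{N_L(\Lambda)\setminus\Lambda}$. We claim that for every $D$,
$$\lim_{L\to\infty}\limsup_n\sum_{\Lambda\text{ connected},\ \operatorname{diam}\Lambda\le D}\|P^L_\Lambda H_\Lambda F\|^2=0.\tag{8}$$

Take $r\ge D$ and $B=N_L(\Lambda)$. By Step 2, $P^L_\Lambda\sum_{u\in\Lambda}Y_u$ equals $\sum_{S\subset\Lambda}\sum_{u\in S}\Pi^B_SY_u$ plus a linear part. The linear part has squared norm at most $C\sum_{u\in\Lambda}\|a^B_u(Y_u)\|^2$.

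For $L'\ge2L$ we have $P^{L'}_\Lambda H_\Lambda F=P^{L'}_\Lambda P^L_\Lambda\sum_{u\in\Lambda}Y_u$. By (6) and (7), the sum in (8) at radius $L'$ is therefore at most $C_D(\kappa(r)+C_r\rho^L)+o(1)$. Let $n$, $L'$, $L$ and $r$ tend to infinity in that order.

**Step 4: boundary terms.** For a directed edge $u\to p$, let $T$ be the set of descendants of $u$, away from $p$, at depths $1,\dots,L$. Let $U$ be the part of $B_{2L}(u)$ on the side of $p$. Define
$$b_{u\to p}=\partial_uE_TF,\qquad \bar b_{u\to p}=E_{T\cup\{u\}\cup U}\,b_{u\to p}.$$
We claim that, with $C$ independent of $L$,
$$\sum_{u\to p}\|b_{u\to p}-\bar b_{u\to p}\|^2\le C.\tag{9}$$

The function $b=b_{u\to p}$ does not depend on the spins in $T\cup\{u\}$. So Lemma 3(b) gives $\|b-\bar b\|^2\le C\sum_{x\in U}\|\partial_xb\|^2$, and here $\partial_xb=\partial_uE_T\partial_xF$. For any $f$, Lemma 3(c) gives
$$\|\partial_uE_Tf\|^2\le C\|\operatorname{Cov}_{T\cup\{u\}}(f,\sigma_u)\|^2\le C\sum_{w\in T\cup\{u\}}\rho^{\operatorname{dist}(u,w)}\|\partial_wf\|^2 .$$
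Take $f=\partial_xF$. A pair $(w,x)$ occurs only for edges $u\to p$ on the geodesic from $w$ to $x$, so its total weight is at most $C/(1-\rho)$. Now (2) proves (9).

**Step 5: vertices minus edges.** Fix $R\ge2$ and let $L\ge2R$. Call a quantity *negligible* if it tends to zero when $n\to\infty$ and then $L\to\infty$.

Let $\Lambda$ range over the balls $B_R(v)$ and the sets $\Lambda_e=N_{R-1}(e)$. Note that $\Lambda_{vv'}=B_R(v)\cap B_R(v')$. The *rim* of $\Lambda$ consists of the vertices at distance $R$ from $v$, respectively $R-1$ from $e$. A rim vertex $u$ has a unique neighbour $p(u)$ in $\Lambda$. Put
$$\Psi_\Lambda=P^L_\Lambda F-\sum_{u\in\operatorname{rim}\Lambda}\bar b_{u\to p(u)}\,\sigma_u .$$
The coefficients $\bar b$ do not depend on the spins in $N_L(\Lambda)$. Hence $P^L_\Lambda\Psi_\Lambda=\Psi_\Lambda$, and for $u\in\Lambda$,
$$Q_u\Psi_\Lambda=P^L_\Lambda X_u\ \text{ off the rim},\qquad \partial_u\Psi_\Lambda=P^L_\Lambda(b-\bar b)_{u\to p(u)}\ \text{ on the rim}.\tag{10}$$

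By Lemma 3(b), (9) and (10), $\sum_\Lambda\|Q_{N_L(\Lambda)}\Psi_\Lambda\|^2\le C_R$. Moreover,
$$\langle H_\Lambda F,\Psi_\Lambda\rangle=\langle P^L_\Lambda H_\Lambda F,\,Q_{N_L(\Lambda)}\Psi_\Lambda\rangle.$$
So by (8) the following quantity is negligible:
$$\mathcal T=\sum_v\langle H_{B_R(v)}F,\Psi_{B_R(v)}\rangle-\sum_e\langle H_{\Lambda_e}F,\Psi_{\Lambda_e}\rangle .$$

We now bound $\mathcal T$ from below. Put $W_u=(\sigma_u-E_u\sigma_u)X_u$. By (10), $\langle X_u,\Psi_\Lambda\rangle$ equals $\|P^L_\Lambda X_u\|^2$ off the rim and $\langle P^L_\Lambda W_u,(b-\bar b)_{u\to p(u)}\rangle$ on the rim.

In these expressions we replace $P^L_\Lambda$ by $\hat P_\Lambda=E_{B_{2L}(u)\setminus\Lambda}$. To bound the error, pass to a subsequence along which
$$\phi(L)=\lim_n\sum_\Lambda\sum_{u\in\Lambda}\big(\|E_{B_L(u)\setminus\Lambda}X_u\|^2+\|E_{B_L(u)\setminus\Lambda}W_u\|^2\big)$$
exists for all $L$. It is bounded and nonincreasing. Since $B_L(u)\subset N_L(\Lambda)\subset B_{2L}(u)$, the total squared change in the vectors is at most $\phi(L)-\phi(2L)+o(1)$. By (9), the error in $\mathcal T$ is negligible.

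Fix $u$. For $v\in B_R(u)\setminus\{u\}$, let $e(v)$ be the edge from $v$ towards $u$. The sets containing $u$ are $B_R(u)$ and the pairs $B_R(v),\Lambda_{e(v)}$. If $\operatorname{dist}(u,v)=R$, then $u$ is on both rims, with the same $p(u)$. Otherwise it is on neither.

Define the projection $\Delta_v=\hat P_{B_R(v)}-\hat P_{\Lambda_{e(v)}}$. Up to a negligible error,
$$\mathcal T=\sum_u\Big[\|\hat P_{B_R(u)}X_u\|^2+\sum_{0<\operatorname{dist}(u,v)<R}\|\Delta_vX_u\|^2+\sum_{p\sim u}\Big\langle{\sum_v}'\Delta_vW_u,\,(b-\bar b)_{u\to p}\Big\rangle\Big].$$
Here $\sum'$ runs over the $v$ at distance $R$ from $u$ in the direction of $p$.

For connected sets containing $u$, the Markov property gives $\hat P_\Lambda\hat P_{\Lambda'}=\hat P_{\Lambda\cap\Lambda'}$. Let $v$ be at distance $R$ from $u$, and let $v'$ be $u$ or another vertex at distance $R$. Then $B_R(v)\cap B_R(v')\subset\Lambda_{e(v)}$, so $\Delta_v\hat P_{B_R(v')}=0$. These $\Delta_v$ are therefore orthogonal to each other and to $\hat P_{B_R(u)}$. Thus
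$$\sum_p\Big\|{\sum_v}'\Delta_vW_u\Big\|^2\le\|(I-\hat P_{B_R(u)})W_u\|^2\le4\|(I-\hat P_{B_R(u)})X_u\|^2 .$$

By (3), (9) and Cauchy–Schwarz, up to a negligible error,
$$\mathcal T\ge1-C\tau(R)-C\sqrt{\tau(R)},$$
with $C$ independent of $R$. For large $R$ this contradicts the negligibility of $\mathcal T$. ∎

## 4. Belief propagation as a sigmoidal signed network

Sections 4 and 5 concern a deterministic sequence of signed $d$-regular graphs with two properties.

- **(S)** $\|A-\frac dn\mathbf 1\mathbf 1^T\|\le\lambda$ and $\lambda_{\max}(A_J)\le\lambda$, for a fixed $\lambda$ with $\theta\lambda<1+\rho^2$.
- **(T)** Deleting $o(n)$ edges leaves a graph $G'$ whose girth tends to infinity.

We work on $G'$ at an inverse temperature $\beta'\in[0,\beta]$, which may depend on $n$. With $s=\tanh\beta'$, we have $t_e=sJ_e$ on retained edges and $t_e=0$ on deleted edges. Messages are indexed by the directed edges of $G$. Constants are uniform in $\beta'$.

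The function $(1+(d-1)s^2)/s$ decreases on $(0,\theta]$. So (S) gives
$$\min_{0\le s\le\theta}\big(1+(d-1)s^2-s\lambda\big)>0.\tag{11}$$

For weights $w$ on directed edges, put $(K_wz)_{u\to v}=\sum_{x\sim u,\,x\ne v}w_{x\to u}z_{x\to u}$.

**Lemma 5.** There is $\varepsilon>0$ such that, if all $|w_{x\to u}|\le\theta$ and $|w-sJ|^2\le\varepsilon n$, then $|z|\le C|z-K_wz|$ for all $z$.

*Proof.* Put $y=z-K_wz$. First let $w=sJ$, and put $Z_u=\sum_{x\sim u}sJ_{xu}z_{x\to u}$. Then $z_{u\to v}+sJ_{uv}z_{v\to u}=Z_u+y_{u\to v}$. Solving the two equations on each edge gives
$$z_{v\to u}=\frac{Z_v-sJ_{uv}Z_u}{1-s^2}+O(|y_{u\to v}|+|y_{v\to u}|).$$
Substituting into the definition of $Z$ gives $|(1+(d-1)s^2-sA_J)Z|\le C|y|$. By (11), $|Z|\le C|y|$, and hence $|z|\le C|y|$.

For general $w$, let $S$ be the set of directed edges where $w$ differs from $sJ$ by more than $\varepsilon^{1/4}$. Then $|S|\le\sqrt\varepsilon\,n$. Let $A_k$ count non-backtracking walks of length $k$. Its generating function is
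$$\sum_kA_k\zeta^k=(1-\zeta^2)\big(1-\zeta A+(d-1)\zeta^2\big)^{-1}.$$
For real $|x|\le\lambda$, the polynomial $1-x\zeta+(d-1)\zeta^2$ has no zero with $|\zeta|\le\theta$. Real zeros are excluded by (11), and non-real zeros have modulus $(d-1)^{-1/2}>\theta$. By compactness and Cauchy's estimate, $\theta^kA_k$ has norm at most $C\alpha^k$ on $\mathbf 1^\perp$, for some $\alpha<1$.

Put $\bar z_x=\max_{x'}|z_{x\to x'}|$. Then $|(K_w^kz)_{u\to v}|\le\theta^k(A_k\bar z)_u$. Splitting off the constant part of $\bar z$ and using $z=\sum_{j<k}K_w^jy+K_w^kz$, we get
$$|1_Sz|\le C_k|y|+C(\alpha^k+d^k\varepsilon^{1/4})|z|.$$
The first case gives $|z|\le C(|y|+\varepsilon^{1/4}|z|+|1_Sz|)$. Choose $k$ large and then $\varepsilon$ small. ∎

**Corollary 6 (secant and tangent).** There are $\varepsilon_0,\delta>0$ such that, for large $n$ and all $L\ge1$, the bound $|h^L|^2\le9\varepsilon_0n$ implies
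$$|h^L|\le C|h^{L+1}-h^L|\qquad\text{and}\qquad M(c^L)\succeq\delta I .$$

*Proof.* By (1), $h^{L+1}=K_wh^L$, where $w=\operatorname{artanh}(t\tanh h^L)/h^L$ is the secant slope, taken to be $t$ at $0$. Both $w$ and $c^L$ have entries of size at most $\theta$. Both are within $C|h^L|+o(\sqrt n)$ of $sJ$. Lemma 5 gives the first claim.

For the second, let $c=\alpha c^L$ with $\alpha\in[0,1]$. Given $x\in\mathbb R^n$, put $z_{u\to v}=(x_u-c_{uv}x_v)/(1-c_{uv}^2)$. Then $x_u=z_{u\to v}+c_{uv}z_{v\to u}$ and $(z-K_cz)_{u\to v}=(M(c)x)_u$. Lemma 5, with $\alpha s$ in place of $s$, gives $|x|\le C|M(c)x|$. So no eigenvalue of $M(\alpha c^L)$ lies in $(-1/C,1/C)$. Since $M(0)=I$, continuity in $\alpha$ proves the claim. ∎

Call a sequence of laws $\nu$ *locally stationary* if, for every fixed $r$,
$$\frac1n\sum_v\|\nu-\nu E_{B_r(v)}\|_{TV}\to0.$$
This holds if $\nu=f^2\pi$ with $\mathcal E(f)=o(n)$, because $\|f^2-E_Bf^2\|_1\le4\|Q_Bf\|$.

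In particular, $\nu_F$ is locally stationary when $\mathcal E(F)=1$ and $\|HF\|\le1$. Indeed, $f=(\sum_u(Q_uF)^2)^{1/2}$ satisfies $(\partial_wf)^2\le\sum_u(\partial_wQ_uF)^2$, so $\mathcal E(f)\le C$ by (2).

**Lemma 7.** There is $C_0$ such that, for locally stationary $\nu$ and each fixed $L\ge1$, we have $|h^{L+1}-h^L|\le C_0\rho^L\sqrt n$ with $\nu$-probability tending to one.

*Proof.* For a retained edge $e=(u\to v)$, let $\Lambda$ consist of $u$ and its descendants away from $v$ to depth $L$. Then
$$E_\Lambda\sigma_u=\tanh(h_e^{L+1}+\beta_e\sigma_v),\qquad E_{\Lambda_{L-1}}\sigma_u=\tanh(h_e^L+\beta_e\sigma_v).$$
Lemma 3(a) gives $E_\Lambda(h_e^{L+1}-h_e^L)^2\le C\rho^{2L}$ pointwise.

Put $\varphi_e=Q_\Lambda[(h_e^{L+1}-h_e^L)^2]$ and $\Phi=\frac1n\sum_e\varphi_e$. It suffices to show that $\mathbb E_\nu\Phi^2=\frac1n\sum_e\mathbb E_\nu[\varphi_e\Phi]\to0$. In each term we may replace $\nu$ by $\nu E_{B_L(u)}$, at total cost $o(1)$. This resampling changes $\Phi$ by $O(1/n)$, and $E_{B_L(u)}\varphi_e=0$. ∎

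Call the zero-field Ising measure on a tree, with no boundary condition, the *free measure*. By Lemma 3(a) we may enlarge $C_0$ so that $d\,\mathbb E(h_e^L)^2\le C_0^2\rho^{2L}$ under the free measure. Fix $L_0\ge1$ with $C_0\sum_{L\ge L_0}\rho^L\le\sqrt{\varepsilon_0}/2$, and define
$$\mathrm{Bad}=\{\sigma:\ |h^{L_0}(\sigma)|^2>\varepsilon_0n\}.$$
Suppose $\nu$ is locally stationary and $\nu(\mathrm{Bad})\to0$. Summing the increments in Lemma 7 and then applying Corollary 6 gives, for each $L\ge L_0$,
$$|h^L|^2\le\min(4\varepsilon_0,\,C\rho^{2L})\,n\quad\text{with $\nu$-probability tending to one.}\tag{12}$$

**Proposition 8 (Bochner inequality).** There is $C_1$ such that, for large $n$, all $\beta'\in[0,\beta]$ and all $F$,
$$\mathcal E(F)\le C_1\Big(\|HF\|^2+\sum_u\|1_{\mathrm{Bad}}\,Q_uF\|^2\Big).$$

*Proof.* Otherwise, along a subsequence, there are $F$ with $\mathcal E(F)=1$, $\|HF\|\to0$ and $\nu_F(\mathrm{Bad})\to0$. Then (12) applies to $\nu_F$. Changing the spins in one ball of radius $2L$ changes $|h^L|^2$ by $O(1)$. So Corollary 6 gives $\nu_F(\mathcal U_L)\to0$ for all $L\ge L_0$. This contradicts Proposition 4. ∎

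Call $\nu$ *paramagnetic* if it is locally stationary and $\lim_L\limsup_n\frac1n\mathbb E_\nu|h^L|^2=0$. By (12), this holds for every locally stationary $\nu$ with $\nu(\mathrm{Bad})\to0$.

**Lemma 9.** If $\nu$ and $\pi$ are paramagnetic, then the relative entropy satisfies $D(\nu\|\pi)=o(n)$.

*Proof.* It suffices to show that all paramagnetic sequences have the same mean energy and the same Shannon entropy, up to $o(n)$.

After resampling $B_{r+L-1}(v)$, the spins in $B_r(v)$ form a tree Ising model with fields $h^L$ at the leaves. Letting $L\to\infty$ shows that, on average over $v$, the law of $\sigma_{B_r(v)}$ converges to the free measure. This handles the energy.

For the entropy, order the vertices uniformly at random, and let $\mathcal P$ be the set of predecessors of $v$. The entropy is $\sum_v\mathbb E\,\mathsf S(\sigma_v\mid\sigma_{\mathcal P})$, where $\mathsf S$ denotes conditional entropy. With $B=B_r(v)$,
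$$\mathsf S(\sigma_v\mid\sigma_{\mathcal P\cup B^c})\le \mathsf S(\sigma_v\mid\sigma_{\mathcal P})\le \mathsf S(\sigma_v\mid\sigma_{\mathcal P\cap B}).$$
The conditional entropy of one bit is uniformly continuous in total variation, so on the left we may replace $\nu$ by $\nu E_B$. Both bounds then depend only on the law on $B_{r+1}(v)$. They converge on average to their values under the free measure.

Under that measure, the two conditional means of $\sigma_v$ differ by at most $2\rho^{2r}$ in mean square. This is Lemma 3(a), applied to the component of $v$ after pinning $\mathcal P\cap B$. So the gap between the bounds tends to zero as $r\to\infty$. ∎

## 5. Continuation in the temperature

Proposition 8 still allows several wells separated by exponentially narrow bottlenecks. We exclude them by induction from $\beta'=0$.

Fix $a\in(0,1]$ and an integer $m\ge50d\beta/a$. Let $\pi_j$ be the Gibbs measure at $\beta_j=j\beta/m$. The density between consecutive measures lies in $[e^{-an/50},e^{an/50}]$. Assume:

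- **(P)** At each $\beta_j$, $\pi_j(\mathrm{Bad})\le e^{-2an}$.

**Proposition 10.** Under (S), (T) and (P), for large $n$, every $\pi_j$ satisfies
$$\operatorname{Var}F\le C_1\mathcal E(F)+2e^{-an/4}\qquad\text{whenever }\|F\|_\infty\le1.\tag{13}$$

*Proof.* We may take $C_1\ge1$, so (13) holds for the product measure $\pi_0$. Suppose it holds for $\pi_{j-1}$, but some $F$ violates it for $\pi_j$ along a subsequence.

Put $F_t=e^{-tH}F$. Since $\frac{d}{dt}\mathcal E(F_t)=-2\|HF_t\|^2$, Proposition 8 and (P) give
$$\mathcal E(F_t)\le e^{-2t/C_1}\mathcal E(F)+4C_1ne^{-2an}.$$
Also $\frac d{dt}\operatorname{Var}F_t=-2\mathcal E(F_t)$. Hence $F^*=F_{n^2}$ satisfies
$$\mathcal E(F^*)\le e^{-an},\qquad \operatorname{Var}F^*\ge\operatorname{Var}F-C_1\mathcal E(F)-e^{-an}\ge e^{-an/4}.$$

Subtract a median from $F^*$, and let $f$ be the positive or negative part, whichever has larger norm. Then $0\le f\le2$ and $\|f\|^2\ge e^{-an/4}/2$. For $0\le y\le e^{-an/8}/2$, the set $\{f>y\}$ therefore has probability between $e^{-an/4}/16$ and $1/2$. Moreover,
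$$\int_0^\infty\mathcal E(1_{\{f>y\}})\,dy\le C\sum_u\|\partial_uF^*\|_1\le C\sqrt n\,e^{-an/2}.$$
So one of these sets, $\mathcal A$, has $\mathcal E(1_{\mathcal A})\le e^{-an/3}$.

The law $\nu=\pi_j(\cdot\mid\mathcal A)$ is locally stationary, because $\mathcal E(1_{\mathcal A})/\pi_j(\mathcal A)\to0$. By (P), $\nu(\mathrm{Bad})\to0$. Thus $\nu$ and $\pi_j$ are paramagnetic, and Lemma 9 gives
$$-\log\pi_j(\mathcal A)=D(\nu\|\pi_j)=o(n).$$

Under $\pi_{j-1}$, the function $1_{\mathcal A}$ therefore has variance at least $e^{-an/50-o(n)}$ and Dirichlet form at most $Ce^{-an/3+an/50}$. This contradicts (13) for $\pi_{j-1}$. ∎

## 6. Proof of Theorem 1

### The hypotheses hold with high probability

**(S).** Friedman's theorem [F] gives $\|A-\frac dn\mathbf 1\mathbf 1^T\|\le2\sqrt{d-1}+o(1)$ with high probability. This also bounds $\lambda_{\max}(-A)$.

For random signs, [MOP] gives $\|A_J\|\le2\sqrt{d-1}+o(1)$ with high probability, provided each ball of some radius $\gg(\log\log n)^2$ contains at most one cycle. Random regular graphs have this property with high probability. Since $2\rho<1+\rho^2$, (S) holds with $\lambda$ slightly above $2\sqrt{d-1}$.

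**(T).** The expected number of cycles of any fixed length is bounded. So for any $k_n\to\infty$, with high probability, deleting at most $k_n$ edges makes the girth tend to infinity. Take $k_n\le\log n$ with $e^{4\beta k_n}\le\sqrt{\omega_n}$. The density between the Gibbs measures on $G$ and $G'$ lies in $[e^{-2\beta k_n},e^{2\beta k_n}]$.

**(P).** Deleting these edges changes $|h^{L_0}|^2$ by $o(n)$. So it suffices to work on $G$ and bound the probability of $\mathcal B=\{|h^{L_0}|^2>\varepsilon_0n/2\}$. Put
$$Z=2^{-n}\sum_\sigma\prod_{uv\in E}(1+sJ_{uv}\sigma_u\sigma_v).$$
We show that, for each fixed $s\in[0,\theta]$,
$$Z\ge e^{-o(n)}\ \text{with high probability},\qquad \mathbb E[Z\,\pi(\mathcal B)]\le e^{-c_0n},\tag{14}$$
where $c_0\in(0,1]$ does not depend on $s$. Markov's inequality then gives (P) with $a=c_0/3$.

*Spin glass.* Fix $G$ satisfying (T). Then $\mathbb EZ=1$. Expanding in even subgraphs gives
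$$\mathbb EZ^2\le\exp\Big(\sum_{\text{cycles }\Gamma}s^{2|\Gamma|}\Big)=e^{o(n)}.$$
Indeed, there are at most $nd(d-1)^{k-1}$ cycles of length $k$, and $o(n)$ for each fixed $k$. Paley–Zygmund and the bounded-differences inequality for $\log Z$ give the first part of (14).

The quantity $\mathbb E[Z\pi(\mathcal B)]$ is the probability of $\mathcal B$ when the products $J_{uv}\sigma_u\sigma_v$ are independent with mean $s$. The sum $|h^{L_0}|^2$ is a function of these products with bounded differences. Its mean is at most $(\varepsilon_0/4+o(1))n$, by the choice of $L_0$. The bounded-differences inequality gives the second part.

*Antiferromagnet.* By [CLMS], the quenched and annealed free energies agree for $\rho<1$; that is, $\frac1n\log Z\to0$ in probability. For the second part we use the configuration model, which is simple with probability bounded below.

Group the pairs $(G,\sigma)$ by the empirical law $p$ of $(\sigma_u,\sigma_v)$ over directed edges. Let $p_1$ be its marginal and $\mu$ the mean of $p_1$. Let $q$ be the law $q(x,y)\propto p_1(x)p_1(y)(1-sxy)$. By Stirling's formula, the class $p$ contributes
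$$\exp\Big(n\Big[\mathsf S(p_1)-\log2+\tfrac d2\log(1-s\mu^2)-\tfrac d2D(p\|q)\Big]+O(\log n)\Big)$$
to $\mathbb EZ$. The bracket is nonpositive and vanishes only at $p^*(x,y)=(1-sxy)/4$. So the classes outside a small neighbourhood of $p^*$ contribute an exponentially small amount, uniformly in $s$ by compactness.

Given $\sigma$ and $p$, the pairing is uniform among those with edge law $p$. Locally it converges to the tree-indexed Markov chain with that edge law. Hence $|h^{L_0}|^2$ has mean at most $\varepsilon_0n/3$ for $p$ near $p^*$.

Such a pairing can be generated from uniform orderings of the plus and of the minus half-edges. A transposition changes $|h^{L_0}|^2$ by $O(1)$. Azuma's inequality completes (14).

Sections 4 and 5 apply to every sequence of instances satisfying the hypotheses. Their conclusions therefore hold uniformly on this high-probability event.

### Parts (a) and (b)

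Transferring (13) from $G'$ to $G$ gives, at every $\beta_j$,
$$\operatorname{Var}F\le\omega_n\mathcal E(F)+e^{-an/5}\|F\|_\infty^2 .$$
This is (a). Integrating it along the semigroup gives
$$\operatorname{Var}(e^{-tH}f)\le\big(e^{-2t/\omega_n}+e^{-an/5}\big)\|f\|_\infty^2.\tag{15}$$
For (b), apply (15) with $f=d\pi_{j-1}/d\pi_j\le e^{an/50}$ and $t=\omega_nn$. Each of the $m$ stages adds an exponentially small total variation error.

### Part (c)

We first bound the messages uniformly in time on the infinite $d$-regular tree. There, a change of spin signs makes all couplings positive and preserves the uniform initial law. The configuration at time $t$ then has two properties.

- It is positively associated, since monotone single-site dynamics preserve positive association [Ha].
- It is a factor of i.i.d. labels. By [BSV], its correlations at distance $k$ are at most $(k+1)(d-1)^{-k/2}$.

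The message $h^L_e$ is an odd function of the spins at depth $L$, with $|\partial_xh_e^L|\le\beta\theta^{L-1}$. Let $\Sigma$ be $\beta\theta^{L-1}$ times the sum of those spins. Both $\Sigma\pm h_e^L$ are increasing, so their covariance is nonnegative (an argument of Newman [N]). Hence
$$\mathbb E(h^L_e)^2\le\operatorname{Var}\Sigma\le C\theta^{2L}\sum_{j=0}^L(d-1)^{L+j}\frac{2j+1}{(d-1)^j}\le C\rho^{3L/2}.$$

By (T) and finite speed of propagation, there is a slowly growing $T_n\to\infty$, with $T_n\le\sqrt n$, such that
$$2^{-n}\sum_\sigma\mathbb E_{\nu_{\sigma,t}}|h^L|^2\le C\rho^{3L/2}n\qquad\text{for all }t\le T_n\text{ and }1\le L\le T_n.$$

Let $f_t=d\nu_{\sigma,t}/d\pi$. The relative entropy starts at most at $Cn$ and decreases at rate at least $4\mathcal E(\sqrt{f_t})$. Choose $\sigma$ uniformly and $t$ uniformly in $[0,T_n]$. By Markov's inequality, with probability at least $1-C/K$,
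$$\mathcal E(\sqrt{f_t})\le\frac{Kn}{T_n},\qquad\sum_{L\le T_n}\rho^{-L}\,\mathbb E_{\nu_{\sigma,t}}|h^L|^2\le Kn .$$

For fixed $K$, any sequence of laws with these properties is paramagnetic. Passing between $G$ and $G'$ affects only $o(n)$ balls and changes relative entropy by $o(n)$. So Lemma 9 and the monotonicity of relative entropy give $\frac1nD(\nu_{\sigma,\sqrt n}\|\pi)\to0$ in probability.

Choose $\epsilon_n\to0$ with $\epsilon_n\ge1/n$ such that this relative entropy is at most $\epsilon_nn$ with high probability. Put $f=\min(f_{\sqrt n},e^{\sqrt{\epsilon_n}\,n})$. By Markov's inequality,
$$\|f_{\sqrt n}-f\|_1\le\frac{\epsilon_nn+1}{\sqrt{\epsilon_n}\,n}\to0 .$$
Apply (15) with $\omega_n=\epsilon_n^{-1/4}$ and $t=\eta n-\sqrt n$. Its right side tends to zero, which proves (c). ∎

## 7. Proof of Theorem 2

Put $b=\theta\sqrt d\le3/4$ and $\lambda=2\sqrt d$. Then $\theta\lambda<1+\rho^2$ for $d\ge10$. Take any sequence satisfying (S) and (T), and work on $G'$ at inverse temperature $\beta$.

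We show that *every* approximate fixed point of (1) is small. As in the Lyapunov computation of [FA], we pair the fixed-point equation with the sigmoid of the state.

Let $h=h^L$ and $\xi=h^L-h^{L+1}$. Put
$$\alpha_{v\to u}=\operatorname{artanh}(t_{uv}\tanh h_{v\to u}),\qquad m_u=\tanh\sum_{v\sim u}\alpha_{v\to u}.$$
On a retained edge write $x=\tanh h_{u\to v}$ and $y=\tanh h_{v\to u}$. Taylor expansion gives, with absolute constants,
$$\alpha_{v\to u}=t_{uv}y+O(\theta^3|y|),\qquad y=m_v-t_{uv}(1-m_v^2)x+O(\theta^2|x|+|\xi_{v\to u}|),$$
and symmetrically for $x$. For small $\theta$ these imply $|h|^2\le C(|m|^2+|\xi|^2)+o(n)$ and
$$\alpha_{v\to u}=t_{uv}m_v-\theta^2(1-m_v^2)m_u+O\big(\theta^3(|m_u|+|m_v|)+|\xi_{u\to v}|+|\xi_{v\to u}|\big).$$
Multiply by $m_u$ and sum over directed edges. Using (S) and $2m_u^2m_v^2\le m_u^4+m_v^4$, we get
$$\sum_um_u\operatorname{artanh}m_u\le\sum_u\Big[\big(2b-b^2+O(d^{-1/2})\big)m_u^2+b^2m_u^4\Big]+C\sqrt n\,|\xi|+o(n).$$

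With $q=m_u^2$, we have $m_u\operatorname{artanh}m_u\ge q+q^2/3+q^3/5+q^4/7$. For $q\in[0,1]$ and $b\le3/4$,
$$(1-b)^2+\Big(\frac13-b^2\Big)q+\frac{q^2}5+\frac{q^3}7\ \ge\ \frac1{16}-\frac{11q}{48}+\frac{q^2}5+\frac{q^3}7\ >\ 0.01 .$$
The last step uses the tangent bounds $q^2\ge0.8q-0.16$ and $q^3\ge0.48q-0.128$. For large $d$ it follows that $|h^L|^2\le C\sqrt n\,|\xi|+o(n)$ for every $\sigma$.

Suppose the gap tends to zero along a subsequence. Let $F$ be a corresponding eigenfunction with $\mathcal E(F)=1$. Then $\|HF\|\to0$, so $\nu_F$ is locally stationary. By Lemma 7 and the last bound, $|h^L|^2\le C\rho^Ln$ with $\nu_F$-probability tending to one. Corollary 6 then gives $\nu_F(\mathcal U_L)\to0$ for all large $L$, contradicting Proposition 4.

So the gap on $G'$ is bounded below along every such sequence. Taking $G'=G$ proves the deterministic statement. For the random models, restoring the $k_n$ deleted edges costs a factor at most $Ce^{4\beta k_n}\le C\sqrt{\omega_n}$. ∎

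## References

- [AC] D. Achlioptas, A. Coja-Oghlan. Algorithmic barriers from phase transitions. FOCS 2008.
- [AKV] N. Anari, F. Koehler, T.-D. Vuong. Trickle-down in localization schemes and applications. STOC 2024.
- [AP] T. Austin, M. Podder. Gibbs measures over locally tree-like graphs and percolative entropy over infinite regular trees. J. Stat. Phys., 2018.
- [BB] R. Bauerschmidt, T. Bodineau. A very simple proof of the LSI for high temperature spin systems. J. Funct. Anal., 2019.
- [BBD] R. Bauerschmidt, T. Bodineau, B. Dagallier. Kawasaki dynamics beyond the uniqueness threshold. arXiv:2310.04609.
- [BHLLR] F. Bencs, B. Huang, D. Z. Lee, K. Liu, G. Regts. On zeros and algorithms for disordered systems II. arXiv:2610.40598.
- [BKMP] N. Berger, C. Kenyon, E. Mossel, Y. Peres. Glauber dynamics on trees and hyperbolic graphs. Probab. Theory Related Fields, 2005.
- [BLO] M. Boban, A. Li, S. Oveis Gharan. Rank-1-perturbed trickledown theorems. arXiv:2609.13138.
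- [BSV] Á. Backhausz, B. Szegedy, B. Virág. Ramanujan graphings and correlation decay in local algorithms. Random Structures Algorithms, 2015.
- [C+] X. Chen, Z. Chen, Z. Chen, Y. Yin, X. Zhang. Rapid mixing on random regular graphs beyond uniqueness. arXiv:2504.03406.
- [CLMS] A. Coja-Oghlan, P. Loick, B. Mezei, G. Sorkin. The Ising antiferromagnet and max cut on random regular graphs. SIAM J. Discrete Math., 2022.
- [CWZ] Z. Chen, C. Wang, X. Zhang. Zero-freeness for random regular graphs up to the replica symmetry breaking threshold. arXiv:2610.40510.
- [DHMR] H. Du, B. Huang, S. Mohanty, A. Rajaraman. Sampling from the Sherrington–Kirkpatrick model up to criticality. arXiv:2610.17717.
- [EKZ] R. Eldan, F. Koehler, O. Zeitouni. A spectral condition for spectral gap. Probab. Theory Related Fields, 2022.
- [F] J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. Mem. Amer. Math. Soc., 2008.
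- [FA] A. Fontan, C. Altafini. The role of frustration in collective decision-making dynamical processes on multiagent signed networks. arXiv:2105.11396.
- [G+] A. Göbel, M. Jenssen, M. Michelen, M. Pappik, W. Perkins, L. Schiller. A simple proof of rapid mixing on random regular graphs beyond uniqueness. arXiv:2606.27545.
- [Ha] T. E. Harris. A correlation inequality for Markov processes in partially ordered state spaces. Ann. Probab., 1977.
- [HMRW] B. Huang, S. Mohanty, A. Rajaraman, D. X. Wu. Weak Poincaré inequalities, simulated annealing, and sampling from spherical spin glasses. STOC 2025.
- [KLR] F. Koehler, H. Lee, A. Risteski. Sampling approximately low-rank Ising models. COLT 2022.
- [L+] K. Liu, S. Mohanty, P. Raghavendra, A. Rajaraman, D. X. Wu. Locally stationary distributions. FOCS 2024.
- [MOP] S. Mohanty, R. O'Donnell, P. Paredes. Explicit near-Ramanujan graphs of every degree. STOC 2020.
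- [MS] D. Mikulincer, Y. Sohn. Fast mixing in Ising models with a negative spectral outlier via Gaussian approximation. arXiv:2512.22803.
- [MSW] F. Martinelli, A. Sinclair, D. Weitz. Glauber dynamics on trees: boundary conditions and mixing time. Comm. Math. Phys., 2004.
- [N] C. M. Newman. Normal fluctuations and the FKG inequalities. Comm. Math. Phys., 1980.
- [OAI] OpenAI. A spectral gap throughout the high-temperature Sherrington–Kirkpatrick phase. Preprint, 2026, github.com/openai/math.
- [W] S. Wang. Optimal mixing of Glauber dynamics for the Sherrington–Kirkpatrick model at β < 1/2. arXiv:2608.22159.
- [WF] Y. Watanabe, K. Fukumizu. Graph zeta function in the Bethe free energy and loopy belief propagation. NeurIPS 2009.
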